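\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\Mg}{\overline{\mathcal M}_g}
\newcommand{\Mgn}{\overline{\mathcal M}_{g,n}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Smooth covers of the moduli of curves\\ with good reduction everywhere}
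\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Mumford \cite{Mu} based his intersection theory for the moduli of stable
curves on a finite cover by a Cohen--Macaulay scheme. Smooth covers were
found by Looijenga \cite{Lo} over $\mathbb C$, and by Pikaart and de Jong
\cite{PdJ} in mixed characteristic, as compactified moduli spaces of curves
with non-abelian level structure; see also \cite{ACV}. These constructions
require inverting the primes that divide the level. Kresch and Vistoli
\cite{KV} produced smooth covers for a large class of stacks over a field.
Spreading out such a cover again loses a finite set of primes.

We show that no prime has to be inverted if one allows a quadratic extension
of $\Q$.

\medskip
\noindent{\bf Theorem \ref{main}.} {\sl
Let $2g-2+n>0$. There is an odd squarefree integer $\Delta$ with the following
property. If $K$ is any quadratic field whose discriminant is divisible by
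$\Delta$, then $\Mgn\otimes\cO_K$ has a finite flat cover by a scheme which is
smooth and projective over $\cO_K$, and on which the boundary is a relative
normal crossings divisor. One can take $\Delta$ prime to any given nonzero
integer.}
\medskip

Thus a positive proportion of the real and of the imaginary quadratic fields
will do. We prove this for all smooth proper Deligne--Mumford quotient stacks
over $\Z$ with projective coarse space. When the fibres are geometrically
connected, it follows that the cohomology of such a stack occurs in a smooth
projective variety over $\Q$ which acquires good reduction everywhere over a
quadratic field (Corollary \ref{cohomology}).

Behind these statements is a local--global principle for integral points,
Theorem \ref{skolem}. Over $\Z$ it says in particular:
{\sl every smooth separated surjective $\Z$-scheme of finite type with
geometrically irreducible generic fibre has an integral point over a number
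field of squarefree discriminant.}

That there is an integral point over {\it some} number field is a theorem of
Rumely \cite{Ru}. Moret-Bailly \cite{MB} gave a geometric proof, which allows
conditions on the field at finitely many places but says nothing about its
ramification elsewhere. Autissier \cite{Au} and Pappas \cite[Appendix]{Pa}
used Rumely's theorem to obtain Bertini theorems over rings of integers.
Their method, applied to the construction of \cite{KV}, would give a smooth
cover over an unspecified number field. What is new here is the control of
the ramification at all primes at once. In positive characteristic,
unramified Skolem problems were studied by Tamagawa \cite{Ta}. Over $\Q$
some ramification is unavoidable, and a squarefree discriminant means that it
is as small as possible wherever it occurs. The use of such fields to produce
unramified extensions of quadratic fields goes back to Uchida \cite{Uc} and
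Yamamoto \cite{Ya}; see also \cite{Ke}.

Our covers fall short of those of \cite{PdJ} in one respect: we do not show
that they can be taken Galois. Also, their fibres become geometrically
connected only when they are viewed over an unramified extension of $\cO_K$.
We do not decide whether $\Mg$, $g\geq 2$, has a finite flat cover by a scheme
smooth over $\Z$ itself.

Here is the plan. Section 2 constructs, following \cite{KV}, a scheme whose
integral points give smooth covers. Section 3 states the results and derives
them from the local--global principle, which is proved in the remaining
sections. Section 4 reduces it to an arithmetic surface. In Section 5 we
consider, as Moret-Bailly does, the divisors on this surface whose equation is
prescribed along the boundary. We do not try to make the discriminant of such
a divisor squarefree. We only ask that each of its fibres have at most one
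double point. This fails in codimension two, so it can be arranged by an
elementary form of Ekedahl's sieve \cite{Ek}. The sieve needs a Bertini
theorem over finite fields that is uniform in the field. Section 6 supplies
the count which, together with Poonen's theorem \cite{Po}, gives this.

\subsection{Notations and conventions}
\begin{enumerate}
\item $F$ is a number field and $R=\cO_F$. A prime $v$ is a nonzero prime
ideal of $R$. Its residue field is $k_v$, and $R_v^{sh}$ is a strict
henselization of $R$ at $v$. Ramification always refers to finite places.
\item A finite extension $L/F$ has {\it squarefree discriminant} if its
relative discriminant is not divisible by the square of a prime.
\item Stacks are Deligne--Mumford stacks. Finite morphisms are representable.
A {\it finite flat cover} is a finite, flat and surjective morphism.
\item $\Mgn$ is the stack of stable $n$-pointed curves of genus $g$ over $\Z$,
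see \cite{DM}, \cite{Kn}.
\item We use Rumely's theorem in the following form
\cite[I, Th\'eor\`eme 1.7]{MB}. Let $C$ be an irreducible scheme, separated,
surjective and of finite type over $R$, with geometrically irreducible generic
fibre. Then $C$ contains an integral closed subscheme which is finite and
surjective over $R$.
\end{enumerate}

\section{Definition of the parameter space}

In this section we reduce the construction of a smooth cover to finding an
integral point of an open subscheme of affine space. The geometry is that of
\cite{KV}, carried out in all characteristics simultaneously.

\subsection{The stacks}

\begin{definition}
A stack $\cX$ over $R$ is {\it admissible} if it is smooth and proper of pure
relative dimension $d$, its coarse space $X$ is projective over $R$, and it
carries a vector bundle $\cE$ of constant rank on whose fibres the
automorphism groups of geometric points act faithfully.
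\end{definition}

No tameness is assumed. Together with $\cX$ we fix finitely many finite
unramified morphisms $\cZ_j\to\cX$ with $\cZ_j$ smooth over $R$. The identity
of $\cX$ is taken to be one of them.

\begin{remark}\label{example}
The stack $\Mgn$ is admissible over $\Z$. Its coarse space is projective by
\cite{Kn}. The third power of the log dualizing sheaf of a stable pointed
curve is very ample, so its direct image can serve as $\cE$. For the $\cZ_j$
we take the gluing morphisms attached to all stable graphs. They are finite
and unramified \cite{Kn}.
\end{remark}

\subsection{The projective bundle}

Let $\cP\to\cX$ be the bundle of lines in $(\cE\oplus\cO)^{\oplus(d+1)}$, and
let $r$ be its relative dimension. Let $Q$ be the coarse space of $\cP$. Some
power of $\cO_{\cP}(1)$ descends to a line bundle on $Q$ which is ample
relative to $X$. This is proved in \cite[Section 3]{KV} by an argument that is
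\'etale local on $X$ and valid over any noetherian base. So we may fix a
closed immersion $Q\subset\PP^t_R$. The geometric fibres of $Q\to X$ have
dimension $r$.

The points of $\cP$ with trivial automorphism group form an open substack. It
maps isomorphically onto an open subscheme $Q^\circ\subset Q$, which therefore
has a smooth morphism to $\cX$. The schemes $Q_j=Q^\circ\times_{\cX}\cZ_j$ are
smooth over $R$, and finite and unramified over $Q^\circ$.

\begin{lemma}\label{small}
The fibres of $Q\setminus Q^\circ$ over $\Spec R$ have dimension less than $r$.
\end{lemma}

\begin{proof}
Let $x$ be a point of $\cX$ over an algebraically closed field $k$, and let
$h\neq1$ be an automorphism of $x$. It acts nontrivially on $\cE_x$ and
trivially on $k$, so it is not a scalar on $\cE_x\oplus k$. Each of its
eigenspaces in $(\cE_x\oplus k)^{d+1}$ thus has codimension at least $d+1$,
and its fixed locus in the projective space has dimension at most $r-d-1$.
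There are finitely many $h$ for each $x$, and the fibres of $X$ have
dimension $d$.
\end{proof}

\subsection{Complete intersections}

Let $\A$ be the affine space over $R$ of $r$-tuples $f=(f_1,\dots,f_r)$ of
forms of degree $d+1$ on $\PP^t$. Write $Y_f\subset Q$ for the zero scheme of
$f$. Let $V\subset\A$ be the set whose geometric points $f$ satisfy:
\begin{enumerate}
\item[(i)] $Y_f$ is contained in $Q^\circ$;
\item[(ii)] $Y_f\to X$ has finite fibres;
\item[(iii)] for each $j$, the differentials of $f_1,\dots,f_r$ are linearly
independent at every common zero in the corresponding geometric fibre of
$Q_j$.
\end{enumerate}

\begin{proposition}\label{parameter}
The set $V$ is open in $\A$ and surjects onto $\Spec R$. If $L/F$ is finite
and $f\in V(\cO_L)$, then $Y=Y_f$ is smooth and projective over $\cO_L$, the
morphism $Y\to\cX\otimes\cO_L$ is a finite flat cover, and each
$Y\times_{\cX}\cZ_j$ is smooth over $\cO_L$. If $d\geq1$ and the geometric
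fibres of $\cX$ are connected, so are those of $Y\to\Spec\cO_L$.
\end{proposition}

\begin{proof}
The universal zero scheme is proper over $\A$, so (i) is an open condition.
Over the resulting open set, the points at which (ii) or (iii) fails form
closed subsets of the universal zero scheme or of a scheme finite over it.
Hence $V$ is open.

Now work over an algebraically closed field over $R$. A general $f$ satisfies
(i) by Lemma \ref{small}. It satisfies (iii) by Bertini's theorem for
unramified morphisms to projective space, which holds in every characteristic
\cite[6.11]{Jo}. For (ii), fix a point $x$ of $X$ with fibre $Q_x$. If
$Q_x\cap Y_f$ is infinite, then some $f_i$ vanishes on a positive-dimensional
irreducible component of $Q_x\cap\{f_1=\dots=f_{i-1}=0\}$. Vanishing on a given
variety of positive dimension imposes at least $d+2$ conditions on forms of
degree $d+1$. So these $f$ form a set of codimension at least $d+2$. As $x$
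moves in a space of dimension $d$, a general $f$ satisfies (ii). Thus $V$
meets every fibre of $\A$.

Let $f\in V(\cO_L)$. Then $Y$ is projective, it maps to $\cX$ by (i), and the
smoothness assertions follow from (iii). The morphism $Y\to\cX\otimes\cO_L$ is
proper, hence finite by (ii). It is surjective because $r$ hypersurfaces have
a common point on the $r$-dimensional projective scheme $Q_x$. It is flat
because, by (ii), the $f_i$ form a regular sequence on the fibres of the
smooth morphism $Q^\circ\to\cX$. Under the last hypothesis the geometric
fibres of $Q$ are irreducible of dimension $r+d>r$. Their intersection with
$r$ hypersurfaces is then connected \cite[7.1]{Jo}.
\end{proof}

\section{Ramification of integral points}

In this section we formulate the local--global principle and deduce the other
results from it.

\subsection{The results}

\begin{theorem}\label{main}
Let $2g-2+n>0$. There is an odd squarefree integer $\Delta$ with the following
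property. If $K$ is any quadratic field whose discriminant is divisible by
$\Delta$, then $\Mgn\otimes\cO_K$ has a finite flat cover by a scheme which is
smooth and projective over $\cO_K$, and on which the boundary is a relative
normal crossings divisor. One can take $\Delta$ prime to any given nonzero
integer.
\end{theorem}

Ordered by discriminant, the quadratic fields in question have density
$\prod_{p\mid\Delta}(p+1)^{-1}$. The general statement is as follows.

\begin{theorem}\label{stacks}
Let $\cX$ be admissible over $R$, with morphisms $\cZ_j\to\cX$ as in
Section~2, and let $\Sigma$ be a finite set of primes. There is a squarefree
ideal $\mathfrak d\subset R$, prime to $2$ and to $\Sigma$, with the following
property. Let $K/F$ be any finite extension in which all primes above
$\mathfrak d$ have even ramification index. Then there is a finite flat cover
$Y'\to\cX\otimes\cO_K$ such that $Y'$ is a smooth projective $\cO_K$-scheme
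and each $Y'\times_{\cX}\cZ_j$ is smooth over $\cO_K$.
\end{theorem}

Both rest on the next theorem, whose proof occupies Sections 4--6.

\begin{theorem}\label{skolem}
Let $V$ be a separated $R$-scheme of finite type whose generic fibre is smooth
and geometrically irreducible. The following are equivalent.
\begin{enumerate}
\item[(a)] $V(R_v^{sh})\neq\emptyset$ for every prime $v$.
\item[(b)] For every finite set $\Sigma$ of primes and every dense open
$U\subset V_F$ there are a finite extension $L/F$ with squarefree
discriminant, unramified above $\Sigma$, and a point of $V(\cO_L)$ whose
generic point lies in $U$.
\end{enumerate}
In particular {\rm (b)} holds if $V$ is smooth and surjective over $R$.
\end{theorem}

Taking $\Sigma=\{v\}$ shows that (b) implies (a). The last assertion follows
from the equivalence by Hensel's lemma.

\begin{remark}
One cannot ask for $L/F$ to be unramified. The scheme
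$\PP^1_\Z\setminus\{0,1,\infty\}$ satisfies (a) and has no $\Z$-point, while
$\Q$ has no nontrivial unramified extension.
\end{remark}

We need the following case of Abhyankar's lemma.

\begin{lemma}\label{abhyankar}
Suppose that the discriminant $\mathfrak d$ of $L/F$ is squarefree and prime
to $2$. Let $K/F$ be a finite extension in which all primes above
$\mathfrak d$ have even ramification index. Then the integral closure $A$ of
$\cO_K$ in $L\otimes_FK$ is finite \'etale over $\cO_K$.
\end{lemma}

\begin{proof}
The exponent of $v$ in $\mathfrak d$ is at least $\sum_{w|v}f_w(e_w-1)$. So for
$v\mid\mathfrak d$ an inertia group at $v$ acts on ${\rm Hom}_F(L,\bar F)$
through a single transposition. Since $v\nmid2$, this action factors through
the unique quotient of order $2$ of the procyclic tame inertia group. An
inertia group of $K$ above $v$ has image of even index in the tame inertia
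group, and therefore acts trivially.
\end{proof}

\begin{proof}[Proof of Theorems \ref{stacks} and \ref{main}]
Apply Theorem \ref{skolem} to the scheme $V$ of Proposition \ref{parameter},
after adding the primes above $2$ to $\Sigma$. We obtain $L/F$, with
discriminant $\mathfrak d$, and a cover $Y\to\cX\otimes\cO_L$. With $A$ as in
Lemma \ref{abhyankar}, put $Y'=Y\otimes_{\cO_L}A$. As $A$ is finite \'etale
over $\cO_K$, the composite $Y'\to\cX\otimes A\to\cX\otimes\cO_K$ has the
properties stated in Theorem \ref{stacks}.

For Theorem \ref{main} use Remark \ref{example}. \'Etale locally, the gluing
morphisms parametrize the intersections of the branches of the boundary. Their
inverse images in $Y'$ are smooth over $\cO_K$, and they have the right
codimension by flatness. Hence the boundary of $Y'$ has relative normal
crossings.
\end{proof}

\subsection{Cohomology}

Weil restriction turns our covers into geometrically connected varieties.

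\begin{corollary}\label{cohomology}
Let $\cX$ be admissible over $\Z$, with connected geometric fibres; for
example $\cX=\Mgn$. There are an odd squarefree integer $\Delta$ and a smooth
projective geometrically connected variety $W$ over $\Q$ such that:
\begin{enumerate}
\item $W_K$ has a smooth projective model over $\cO_K$, for every quadratic
field $K$ whose discriminant is divisible by $\Delta$;
\item for all $i$ and $\ell$, the representation
$H^i(\cX_{\bar\Q},\Q_\ell)$ of ${\rm Gal}(\bar\Q/\Q)$ is a direct summand of
$H^i(W_{\bar\Q},\Q_\ell)$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $d=0$, take a point. Otherwise let $L$, $Y$ and $A$ be as in the preceding
proof. Let $Y_L$ be the generic fibre of $Y$, which is geometrically connected
over $L$, and put $W=\Res_{L/\Q}Y_L$. The scheme
$\Res_{A/\cO_K}(Y\otimes_{\cO_L}A)$ is a model of $W_K$; see \cite[7.6]{BLR}.
After a finite \'etale extension of $\cO_K$ it becomes a product of smooth
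projective schemes. So it is smooth and projective.

The variety $W_{\bar\Q}$ is the product of the conjugates of $Y_L$, and
$Y_L\otimes_\Q\bar\Q$ is their disjoint union. For $i>0$, the K\"unneth
components of $H^i(W_{\bar\Q},\Q_\ell)$ involving only one factor thus form a
Galois-stable direct summand isomorphic to $H^i(Y_L\otimes_\Q\bar\Q,\Q_\ell)$.
The trace map of the finite flat cover $Y_L\to\cX_\Q$ splits
$H^i(\cX_{\bar\Q},\Q_\ell)$ off from the latter. The case $i=0$ is trivial.
\end{proof}

\subsection{Non-abelian level structures}

Let $g\geq2$ and let $G$ be a finite group. A geometrically connected \'etale
$G$-cover of a curve defines a Teichm\"uller structure of level $G$ in the
sense of \cite{DM} and \cite{PdJ}. Such covers make sense without inverting
$\#G$. Let $\cH$ be the stack over $\Z$ of $G$-torsors $\tilde C\to C$, where
$C$ and $\tilde C$ are smooth proper curves with connected geometric fibres
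and $C$ has genus $g$. \'Etale covers deform uniquely with their base, so
$\cH$ is smooth over $\Z$.

\begin{corollary}
Let $\cH'$ be a connected component of $\cH\otimes R$ with geometrically
connected generic fibre. Then $\cH'$ has an $\cO_L$-point, for some $L/F$ with
squarefree discriminant, if and only if $\cH'\to\Spec R$ is surjective. If $G$
is generated by $g$ elements, there is such a component for $F=\Q$.
\end{corollary}

\begin{proof}
Adding a tricanonical embedding of $\tilde C$ gives a torsor $V\to\cH'$ under
a projective linear group. The automorphism scheme of a curve of genus at
least $2$ is finite \cite{DM}, so $V$ is an open subscheme of a scheme finite
over the Hilbert scheme of smooth tricanonical curves. It is smooth over $R$,
with geometrically connected generic fibre. The first assertion follows from
Theorem \ref{skolem}.

For the second, glue copies of $\PP^1_\Z$ at $0,1,\infty$ according to a
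connected trivalent graph with first Betti number $g$. Deform this stable
curve over $\Z[[q]]$ so that every node has equation $xy=q$. The fundamental
group of the graph is free of rank $g$, and a surjection onto $G$ gives a
$G$-torsor over the curve at $q=0$, with connected geometric fibres. It
extends to the curve over $\Z[[q]]$ by Grothendieck's existence theorem. The
extension is proper and flat with reduced geometric fibres, so these remain
connected. We obtain a $\Z((q))$-point of $\cH$. The connected component
through it surjects onto $\Spec\Z$. Its generic fibre is irreducible and has a
point over $\Q((q))$, a field in which $\Q$ is algebraically closed. Hence
that fibre is geometrically connected.
\end{proof}

\section{Reduction to an arithmetic surface}

We begin the proof that (a) implies (b) in Theorem \ref{skolem}. Replacing $V$
by $V\times\A^1$ and shrinking $U$, we may assume that $U$ is affine of
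positive dimension. The reductions in this section follow \cite{MB}, except
that we keep track of smoothness over $R$.

\subsection{A curve through the local points}

\begin{lemma}\label{curve}
There are a regular projective flat $R$-scheme $\tilde P$, whose generic fibre
is a smooth geometrically connected curve, an open subscheme
$C\subset\tilde P$, and an $R$-morphism $C\to V$ such that:
\begin{enumerate}
\item $C$ is smooth over $R$, and $C_F$ is affine and maps into $U$;
\item for each $v$, exactly one irreducible component of $\tilde P_v$
meets $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F_v^{sh}$ be the fraction field of $R_v^{sh}$; it is algebraic over $F$.
The set $V(R_v^{sh})$ is nonempty and open in $V(F_v^{sh})$ for the valuation
topology. Since $V_F$ is smooth and geometrically irreducible, this set is
Zariski dense, by the implicit function theorem for henselian fields. So there
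is $\xi_v\in V(R_v^{sh})$ whose generic point maps to a closed point
$x_v\in U$.

Any one closed point of $U$ extends to a morphism to $V$ from a finite \'etale
cover of a dense open subset of $\Spec R$. It can therefore serve as $x_v$ for
almost all $v$, and we may assume that the set of all $x_v$ is finite. By
Bertini's theorem \cite{AK} there is a smooth geometrically irreducible closed
curve $\Gamma\subset U$ containing this set.

Embed $V$ as an open subscheme of a proper $R$-scheme $\bar V$ (Nagata). Let
$\tilde P$ be a desingularization of the closure of $\Gamma$ in $\bar V$. It
exists and is projective over $R$ by the theorems of Lipman and Lichtenbaum
\cite[Section 8.3]{Liu}. Let $C'\subset\tilde P$ be the set of points which
map to $V$ and at which $\tilde P$ is smooth over $R$. By properness $\xi_v$
lifts to $\tilde P$. An $R_v^{sh}$-point of a regular $R$-scheme lies in the
smooth locus \cite[3.1, Proposition 2]{BLR}. Hence $C'$ meets every fibre.

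Only finitely many fibres of $\tilde P$ are reducible. In each of them choose
a component that meets $C'$, and remove the other components from $C'$. Remove
also the closure of $\tilde P_F\setminus\Gamma$, which is finite over $R$.
What remains is the required $C$.
\end{proof}

\subsection{Contraction}

\begin{lemma}\label{model}
There is an open immersion of $C$ into an integral closed subscheme
$P\subset\PP^s_R$ such that:
\begin{enumerate}
\item $P_F=\tilde P_F$, and every fibre $P_v$ is an irreducible curve;
\item $Z=P\setminus C$, with its reduced structure, is finite and surjective
over $R$;
\item the coordinate $x_0$ vanishes nowhere on $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Rumely's theorem $C$ contains an integral subscheme $E$, finite and
surjective over $R$. It is an effective Cartier divisor on $\tilde P$. Since
$E$ is affine, the maps
$$H^1(\tilde P,\cO((a-1)E))\longrightarrow H^1(\tilde P,\cO(aE))$$
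are surjective. The modules are noetherian, so the maps are bijective for
large $a$. For such $a$ every section of $\cO(aE)|_E$ extends to $\tilde P$,
and $\cO(aE)$ is generated by its sections.

Let $\tilde P\to P$ be the first map in the Stein factorization of the
morphism defined by $\cO(aE)$. It is an isomorphism on generic fibres. It
contracts exactly those components of fibres that miss $E$, that is, those
that miss $C$. By Zariski's main theorem it is an open immersion on $C$. The
fibres of $P$ are irreducible and $C_v$ is dense in $P_v$, so $Z$ is finite
over $R$. It is surjective because $C_F$ is affine.

Now $E$ is a Cartier divisor on $P$ of positive degree on every fibre, so it
is ample. Embed $P$ by a very ample $\cO(bE)$, taking for $x_0$ the section
with divisor $bE$.
\end{proof}

It remains to find an $\cO_L$-point of $C$, with $L$ as in (b).

\section{Completion of proof}

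We keep the notation of Lemma \ref{model}. Let $\gamma$ be the genus of $P_F$,
let $\delta$ be its degree in $\PP^s$, and let $z$ be the degree of $Z_F$.
Enlarge $\Sigma$ so that it contains the primes above $2$, the primes over
which $P$ is not smooth or $Z$ is not \'etale, and the primes with
$\#k_v\leq6\gamma+7$. This set is now fixed. In particular it does not depend
on the integer $m$ below.

\subsection{Divisors that avoid the boundary}

Let $\cI\subset\cO_P$ be the ideal of $Z$. For $m\geq1$ put
$$\Lambda=H^0(P,\cI(m)),\qquad \nu=m\delta .$$
The $R$-module $\Lambda$ is finitely generated and projective. Let
$\A_\Lambda$ be the associated vector bundle, so that
$\A_\Lambda(R')=\Lambda\otimes_RR'$. For a point $u$ of $\A_\Lambda$, let $D_u$
be the zero scheme on $P$ of
$$x_0^m+u .$$

This section does not vanish at any point of $Z$. Every component of a
geometric fibre of $P$ meets $Z$, since these components are Galois conjugate
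and $Z$ meets every fibre. So the section vanishes on no such component. It
follows that the universal zero scheme is a relative Cartier divisor in the
smooth curve $C\times\A_\Lambda\to\A_\Lambda$. It is finite and flat of degree
$\nu$ over $\A_\Lambda$.

Let $B\subset\A_\Lambda$ be the locus over which its geometric fibres have at
most $\nu-2$ points. The number of geometric points in the fibres of a finite
flat morphism is lower semicontinuous, so $B$ is closed.

\begin{proposition}\label{local}
For all sufficiently large $m$:
\begin{enumerate}
\item $B_F$ has codimension at least $2$ in the generic fibre of $\A_\Lambda$;
\item for every prime $v$ there is $u_v\in\Lambda\otimes k_v$ such that
$D_{u_v}$ is \'etale over $k_v$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $m$ so large that $\nu-z-2\gamma+1\geq\max(4,\,\nu/2+1)$. Let $k$ be $F$,
or $k_v$ with $v\notin\Sigma$. Then $P_k$ is smooth and geometrically
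connected of genus $\gamma$, and $\cO(m)(-Z_k)$ has degree greater than
$2\gamma-2$. By cohomology and base change,
$$\Lambda\otimes k=H^0(P_k,\cO(m)(-Z_k)).$$
So part 1 is Lemma \ref{codim}, and part 2 for all $v\notin\Sigma$ at once is
Lemma \ref{count}.

For $v\in\Sigma$ we use the following case of \cite[Theorem 1.2]{Po}. Let
$P_0\subset\PP^s$ be a closed subscheme over a finite field. Let
$Z_0\subset P_0$ be a finite subscheme on which $x_0$ is invertible, such that
$P_0\setminus Z_0$ is a smooth curve. Then for all large $m$ there is a form
$f$ of degree $m$, equal to $x_0^m$ on $Z_0$, whose zero scheme in
$P_0\setminus Z_0$ is smooth of dimension $0$.

Apply this with $P_0=P_v$ and $Z_0=Z\otimes k_v$. The ideal $\cI_0$ of $Z_0$ in
$P_v$ is a quotient of $\cI$. By Serre vanishing,
$\Lambda\to H^0(P_v,\cI_0(m))$ is surjective for large $m$. A preimage of
$f-x_0^m$ gives $u_v$. Since $\Sigma$ is finite, this imposes only finitely
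many further lower bounds on $m$.
\end{proof}

\subsection{The sieve}

The next lemma is a well-known form of Ekedahl's Chinese remainder theorem
\cite{Ek}. We include the short proof.

\begin{lemma}\label{sieve}
Let $\Lambda\neq0$ be a finitely generated projective $R$-module, and let
$B\subset\A_\Lambda$ be closed, with $B_F$ of codimension at least $2$. Suppose
that for every $v$ we are given $u_v\in\Lambda\otimes k_v$ outside $B$. Then
for any finite set $\Sigma$ of primes there is $u\in\Lambda$ which reduces to
$u_v$ for $v\in\Sigma$, and whose reduction lies outside $B$ at every prime.
\end{lemma}

\begin{proof}
A coset of a subgroup of finite index in $\Lambda$ is Zariski dense in
$\Lambda\otimes\bar F$. So there is $a\in\Lambda$, not in $B_F$, that reduces
to $u_v$ for $v\in\Sigma$. The set $T$ of primes at which $a$ reduces into $B$
is finite and disjoint from $\Sigma$.

The lines joining $a$ to the points of $B(\bar F)$ lie in a proper closed
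subset, by the hypothesis on the codimension. Choose $b\in\Lambda$ outside
this subset, reducing to $u_v$ for $v\in\Sigma\cup T$. The inverse image of
$B$ under
$$\A^1_R\longrightarrow\A_\Lambda,\qquad \tau\longmapsto a+\tau(b-a),$$
has empty generic fibre, so it lies over a finite set $T'$ of primes. Choose
$\tau\in R$ congruent to $1$ at the primes of $T$, and to $0$ at those of
$T'\setminus T$. Then $u=a+\tau(b-a)$ has the required properties.
\end{proof}

\subsection{The discriminant}

Fix $m$ as in Proposition \ref{local}, and let $u\in\Lambda$ be given by Lemma
\ref{sieve}. The scheme $D=D_u\subset C$ is finite and flat of degree $\nu$
over $R$. It is \'etale above $\Sigma$, and therefore generically \'etale.
Each of its geometric fibres has at least $\nu-1$ points.

Choose a place of $\bar F$ above a prime $v$. The reduction map
$$D(\bar F)\longrightarrow D(\bar k_v)$$
is surjective, as $D$ is finite and flat. Its source has $\nu$ elements. So it
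is bijective, or it identifies exactly one pair of points. The inertia group
preserves each fibre of this map. Hence it acts on $D(\bar F)$ trivially or
through a single transposition, and the action is trivial if $v\in\Sigma$.

Let $L$ be the residue field of a point of $D_F$. Then
${\rm Hom}_F(L,\bar F)$ is a Galois orbit in $D(\bar F)$, and the same
description of inertia holds for it. As $\Sigma$ contains the primes above
$2$, the extension $L/F$ is tame. The exponent of $v$ in its discriminant is
therefore $[L:F]$ minus the number of inertia orbits. This is at most $1$, and
it is $0$ for $v\in\Sigma$. Finally, the composite
$$\Spec\cO_L\longrightarrow D\subset C\longrightarrow V$$
has its generic point in $U$. This proves Theorem \ref{skolem}.\qed

\section{Computations for a linear system on a curve}

Let $P$ be a smooth projective geometrically connected curve of genus $\gamma$
over a perfect field $k$. Let $Z$ be an effective divisor of degree $z$, let
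$\mathcal L$ be a line bundle of degree $\nu$, and let $\sigma$ be a section of
$\mathcal L$ that vanishes nowhere on $Z$. We assume $z\geq1$ and
$$N:=\nu-z-2\gamma+1\ \geq\ \max(4,\ \nu/2+1).$$
Consider the affine space of sections
$$S=\sigma+H^0(P,\mathcal L(-Z)).$$
By Riemann--Roch it has dimension $N+\gamma$.

\subsection{Multiple zeros}

\begin{lemma}\label{conditions}
Let $E$ be an effective divisor disjoint from $Z$. The sections in $S$ that
vanish on $E$ form either the empty set or an affine subspace of codimension
at least $\min(\deg E,N)$.
\end{lemma}

\begin{proof}
If there are such sections, they form a coset of $H^0(\mathcal L(-Z-E))$. The
degree of this bundle is $2\gamma-1+N-\deg E$. If $\deg E\leq N$, the bundle is
nonspecial and has $N+\gamma-\deg E$ independent sections. Otherwise its degree
is at most $2\gamma-2$, and it has at most $\gamma$ independent sections.
\end{proof}

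\begin{lemma}\label{codim}
Over $\bar k$, the sections in $S$ with at most $\nu-2$ distinct zeros form a
set of codimension at least $2$.
\end{lemma}

\begin{proof}
Such a section vanishes on a divisor $3x$ or $2x+2y$, with $x,y\notin Z$. By
Lemma \ref{conditions} the two cases have codimension at least $3-1$ and
$4-2$.
\end{proof}

\subsection{Finite fields}

\begin{lemma}\label{count}
If $k$ is finite with $q>6\gamma+7$ elements, then some $k$-rational section in
$S$ has \'etale zero scheme.
\end{lemma}

\begin{proof}
If the zero scheme is not \'etale, it contains $2x$ for some closed point
$x\notin Z$, of degree $e\leq\nu/2$. By the Weil bound there are at most $cq^e$
closed points of degree $e$, where $c=2\gamma+2$. By Lemma \ref{conditions},
the proportion of sections in $S$ whose zero scheme is not \'etale is at most
$$\sum_{2e\leq N}cq^{e}q^{-2e}+\sum_{N<2e\leq\nu}cq^{e}q^{-N}
\ \leq\ \frac{c}{q-1}+2cq^{\nu/2-N}\ \leq\ \frac{3c}{q-1}\ <\ 1. \qedhere$$
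\end{proof}

\end{document}
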